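\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\e}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\cut}[1]{\lVert #1\rVert_{\square}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\Ack}{Ack}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\VC}{VC}

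\begin{document}
\title[Growth of strong regular partitions]{Growth of strong regular partitions:\\ a classification in every uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Terry asked how fast regular partitions can grow in a hereditary property of hypergraphs. For strong regularity, partial answers were known in uniformity $3$. We give a classification for every uniformity $k\geq 3$, every level $j<k$ of the decomposition, and every error function that is at least a fixed polynomial. For polynomial error functions, the partition of the $j$-tuples grows at a constant, polynomial or exponential rate, or like the $r$-th Ackermann function of $\e^{-\Theta(1)}$ for some $j<r\leq k$. Each class is characterized combinatorially. We also prove Terry's two conjectures on the pairs partition of a $3$-graph. In particular, infinite $\VC_2$-dimension forces this partition to have wowzer size, where the previous lower bound was a single exponential.
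\end{abstract}
\maketitle

\section{Introduction}

Szemer\'edi's regularity lemma requires tower-many parts in general \cite{G97}, but only polynomially many for graphs of bounded VC-dimension \cite{AFN,LS}. In the series \cite{T1,T2,T3,T4}, Terry set out to find all such jumps for hypergraphs. A \emph{hereditary property} is a class of finite $k$-graphs closed under isomorphism and induced subhypergraphs. We always assume it has arbitrarily large members. The problem is to list the rates at which the regular partitions of such a class can grow as the error tends to $0$.

For weak regularity, which partitions only the vertices, the problem is solved. The rate is constant, polynomial, exponential or tower, and the last jump is governed by slicewise VC-dimension. For $k=3$ this is due to Terry \cite{T1,T2}, with the sharp exponential bound supplied by Gishboliner, Shapira and Wigderson \cite{GSW1}. Sheats and Terry \cite{ST} extended it to all $k$.

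Much less is known about strong regularity, the version behind the counting and removal lemmas \cite{G06,G07,RS}. Here one partitions the $j$-tuples for every $j<k$, so there are $k-1$ growth functions, and they depend also on a function controlling the quasirandomness of the partitions themselves. Moshkovitz and Shapira \cite{MS} showed that the vertex partition of a general $k$-graph can require the $k$-th Ackermann function. Classification results exist only for $k=3$. There Terry defined functions $T_{\calH}(\e_1,\e_2)$ and $L_{\calH}(\e_1,\e_2)$, measuring the vertex partition and the pairs partition (see Section \ref{sec:three}). The first is studied in \cite{T3,GSW2}. For the second, the following is known.

\begin{theorem}[Terry \cite{T22,T4}]\label{thm:terry}
Let $\calH$ be a hereditary property of $3$-graphs, and let $\e_2$ lie below a suitable polynomial. If $\calH$ has finite $\VC_2$-dimension, then $L_{\calH}$ is constant or polynomial in $\e_1^{-1}$. Otherwise $L_{\calH}\geq 2^{\e_1^{-c}}$ for some $c>0$.
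\end{theorem}

Terry conjectured in \cite{T4} that in the last case $L_{\calH}$ is at least a tower for some $\e_2$, and that this case contains no further jumps. Shapira asked for the growth rates when $\e_2$ is polynomial (see \cite{T3,T4}).

We solve the classification problem in all uniformities and at all levels. To state the result we need a definition of regularity for $k$-graphs. Ours is a version of that of R\"odl and Schacht \cite{RS}, written for ordered tuples as in \cite{T4}, and with summed errors as in \cite{FL}. We identify a $k$-graph $H$ on $V$ with its indicator function on $V^k$. A \emph{cylinder intersection} in $V^j$ is a set of the form $\{x: x_I\in S_I\text{ for all }I\subseteq[j]\text{ with }|I|=j-1\}$. When $j=1$ these are just $\emptyset$ and $V$. For $f:V^j\to\mathbb{R}$, let $\cut{f}=\max_S|\E f\one_S|$, the maximum being over cylinder intersections.

\begin{definition}\label{def:reg}
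A \emph{decomposition} of $V$ is a sequence $\calP=(\calP_1,\dots,\calP_{k-1})$, where $\calP_j$ is a partition of $V^j$ into \emph{cells}, each contained in a polyad. Here two $j$-tuples lie in the same \emph{polyad} if their corresponding $(j-1)$-subtuples lie in the same cells, and the only polyad in $V^1$ is $V$. Write $K(C)$ for the polyad containing the cell $C$, and $d_C=|C|/|K(C)|$. Let $\ell_j(\calP)$ be the largest number of cells of $\calP_j$ in one polyad, and let $|\calP|=\max_j\ell_j(\calP)$.

An \emph{error function} is a nondecreasing $\Psi:[1,\infty)\to\N$ with $\Psi(x)\geq x^{2^{k+2}}$. We call $\calP$ \emph{$(\e,\Psi)$-regular for $H$} if
\begin{enumerate}
\item[(R1)] $\sum_{C\in\calP_j}\cut{\one_C-d_C\one_{K(C)}}\leq 1/\Psi(|\calP|/\e)$ for each $2\leq j\leq k-1$, and
\item[(R2)] $\sum_K\cut{(H-d_H(K))\one_K}\leq\e$, where $K$ ranges over the polyads in $V^k$ and $d_H(K)$ is the average of $H$ on $K$.
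\end{enumerate}
\end{definition}

\begin{definition}
Let $L^j_{\calH}(\e,\Psi)$ be the least $\ell$ for which there is $T$ such that every sufficiently large $H\in\calH$ has an $(\e,\Psi)$-regular decomposition with $\ell_j(\calP)\leq\ell$ and $|\calP|\leq T$.
\end{definition}

Since $T$ is unrestricted, a lower bound on $L^j_{\calH}$ says that no bounded amount of partitioning at the other levels can make level $j$ small. The growth rates are organized by one integer.

\begin{definition}
We say $\calH$ \emph{realizes} an array $F:[n]^k\to\{0,1\}$ if some $H\in\calH$ has distinct vertices $v^i_t$ ($i\in[k]$, $t\in[n]$) with $H(v^1_{a_1},\dots,v^k_{a_k})=F(a)$ for all $a$. The \emph{rank} of $\calH$ is the largest $r\in[k]$ such that $\calH$ realizes all arrays, of all sizes, which depend only on the first $r$ coordinates. If there is no such $r$, the rank is $1$.
\end{definition}

Rank $1$ means that $\calH$ is close to finite slicewise VC-dimension \cite{ST}. For $k=3$, rank $3$ means infinite $\VC_2$-dimension \cite{T4}.

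Write $f^{(n)}$ for the $n$-th iterate of $f$. The Ackermann functions are $\Ack_1(n)=2^n$ and $\Ack_{j+1}(n)=\Ack_j^{(n)}(1)$. Thus $\Ack_2=\Tw$ is the tower function and $\Ack_3$ is the wowzer function. Given $\Psi$, define in the same way
$$
A_1(n)=\Psi(2^n)\quad\text{and}\quad A_{j+1}(n)=A_j^{(n)}(1).
$$

\begin{theorem}\label{thm:main}
Let $k\geq3$, let $\calH$ be a hereditary property of $k$-graphs of rank $r$, let $\Psi$ be an error function, and let $1\leq j\leq k-1$. The following hold for small $\e$, with implied constants depending only on $\calH$.
\begin{enumerate}
\item If $j<r$, then $L^j_{\calH}(\e,\Psi)=A_r(\e^{-\Theta(1)})$.
\item If $j=r$, then $L^j_{\calH}(\e,\Psi)$ is $O(1)$, $\e^{-\Theta(1)}$ or $2^{\e^{-\Theta(1)}}$. Which of these holds does not depend on $\Psi$, and the last requires $r\leq k-2$.
\item If $j>r$, then $L^j_{\calH}(\e,\Psi)=1$.
\end{enumerate}
Every possibility listed occurs.
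\end{theorem}

If $\Psi$ is polynomial, then $\Ack_r(n)\leq A_r(n)\leq\Ack_r(O(n))$ for $r\geq2$. The possible rates at level $j$ are then exactly
$$
\text{constant},\quad\text{polynomial},\quad\text{exponential (if $j\leq k-2$)},\quad\Ack_{j+1},\ \dots,\ \Ack_k.
$$
The three classes in (2) are characterized in Section \ref{sec:main}. Our construction also applies to Terry's exact definitions, where it proves both conjectures from \cite{T4}.

\begin{theorem}\label{thm:three}
There are absolute constants $c,C>0$ such that the following holds for all small $\e_1$. Let $\calH$ be a hereditary property of $3$-graphs of infinite $\VC_2$-dimension. Let $\e_2:\N\to(0,1]$ be nonincreasing with $\e_2(x)\leq(\e_1/x)^{40}$, and put $\Phi(x)=\Tw(\lceil1/\e_2(x)\rceil)$. Then $L_{\calH}(\e_1,\e_2)$ and $T_{\calH}(\e_1,\e_2)$ both lie between
$$
\Phi^{(\lfloor\e_1^{-c}\rfloor)}(1)\quad\text{and}\quad\Phi^{(\lfloor\e_1^{-C}\rfloor)}(1).
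$$
\end{theorem}

In particular, for polynomial $\e_2$ the pairs partition grows at a constant, polynomial or wowzer rate. The upper bound in Theorem \ref{thm:three} is the known one \cite{G07,T3}.

Several ideas below come from earlier work. Forcing a partition to approximately refine a rapidly growing sequence of partitions is Gowers' method \cite{G97}. Garbe and Hladk\'y \cite{GH} showed that, for graphs, degree conditions already force a tower. Using a hard partition of $(j-1)$-tuples as one side of a bipartite construction is due to Moshkovitz and Shapira \cite{MS}. Approximation by relations of lower arity was proved without bounds by Chernikov and Towsner \cite{CT}; see also \cite{TW}, and \cite{GSW1} for a quantitative form in rank $1$. The count of arrays in our proof of it follows \cite{CPT,T18}. Proposition \ref{prop:ral} is a quantitative form of the regular approximation lemma of \cite{RS}, proved with Tao's entropy increment \cite{Tao} along the lines used for graphs in \cite{CF,MS2}.

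Theorem \ref{thm:main} optimizes each level separately. In the constant and polynomial cases of (2), we do not know whether a single decomposition can be optimal at all levels. We have also not determined the exponents in (1).

\subsection{Notation}
We write $[n]=\{1,\dots,n\}$, and $x_I$ for the subtuple of $x$ indexed by $I$, in its original order. Given sets $U_1,\dots,U_k$, let $U_I=\prod_{i\in I}U_i$. Cylinder intersections and the cut norm are defined on such products as above. When a position $i$ is understood, $(x,z)$ is the tuple obtained by inserting $z$ into $x$ at that position. Random elements of finite sets are uniform, logarithms are to base $2$, and real arguments of $A_j$ are rounded down. The functions $A_j$ are nondecreasing and satisfy $2^n\leq A_j(n)\leq A_{j+1}(n)$.

For random variables $X$ and $Y$, we say \emph{$X$ determines $Y$ with error $\gamma$} if $\PP[g(X)\neq Y]\leq\gamma$ for some function $g$. We call $g(X)$ the \emph{prediction} of $Y$.

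\section{Preliminaries}

We first give two counting lemmas, then isolate the consequences of regularity needed for the Ackermann lower bounds, and finally list the standard results we quote.

\subsection{Counting and random functions}

\begin{lemma}\label{lem:count}
Let $(y_a)_{a\in Y}$ be independent random vertices, and let $\calE$ be a family of nonempty subsets of $Y$. For $e\in\calE$, let $f_e$ be a $[0,1]$-valued function of $y_e$ with $\cut{f_e-d_e}\leq\eta$, where $d_e\in[0,1]$. Let $u$ be a product of $[0,1]$-valued functions, each of which omits a variable from every $e\in\calE$. Then
$$
\Big|\E\Big[u\prod_{e}f_e\Big]-\E[u]\prod_ed_e\Big|\leq|\calE|\eta .
$$
\end{lemma}
\begin{proof}
Replace the $f_e$ by $d_e$ one at a time, in order of nonincreasing $|e|$. When $f_e$ is replaced, every other remaining factor omits a variable of $e$. After fixing the variables outside $e$, the product of these factors is an average of indicators of cylinder intersections. So each replacement costs at most $\eta$.
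\end{proof}

To apply this to a decomposition, let $f_C$ equal $\one_C$ on $K(C)$ and $d_C$ elsewhere. Then $f_C-d_C=\one_C-d_C\one_{K(C)}$. If $C$ is a cell or a polyad, let $C_I$ be the cell containing $x_I$ for $x\in C$. For a downward closed family of nonempty sets $I$, the product $\prod_If_{C_I}(x_I)$ is the indicator that $x_I\in C_I$ for all these $I$. Indeed, a minimal $I$ with $x_I\notin C_I$ contributes the factor $0$.

There are at most $|\calP|^{2^k}$ cells or polyads at each level. If $\e\leq1/2$, then $\xi:=1/\Psi(|\calP|/\e)$ satisfies
\begin{equation}\label{eq:xi}
2^{k+1}|\calP|^{2^k}\xi\leq\e .
\end{equation}

\begin{lemma}\label{lem:random}
Let $|U_1|=\dots=|U_j|=n\to\infty$. Each of the following holds with probability $1-o(1)$.
\begin{enumerate}[(a)]
\item If the values of $g:U_{[j]}\to[0,1]$ are independent random variables, then $g$ is within $o(1)$ of its pointwise mean in cut norm.
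\item Fix $m$ and $Q$, and let $\rho:U_{[j]}\to[m]$ be random. Whenever $U_{[j]}$ is partitioned into at most $Q$ cylinder intersections and $\hat\rho$ takes at most $\ell$ values on each, we have $\PP_x[\hat\rho(x)=\rho(x)]\leq\ell/m+o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is Hoeffding's inequality with a union bound over at most $2^{jn^{j-1}}$ cylinder intersections. For (b), apply (a) to the functions $\one_{\rho=a}$.
\end{proof}

\subsection{Coherent and smooth decompositions}

For $x\in V^j$ with $j<k$, let $c_j(x)$ be the cell of $x$. For $x\in V^k$, let $c_k(x)$ consist of the polyad of $x$ and the bit $H(x)$.

\begin{definition}
We call $\calP$ \emph{$\alpha$-coherent for $H$} if for all $2\leq j\leq k$, all positions $i\in[j]$ and all $Z\subseteq V$, there is a function $\nu$ with
$$
\E_{x\in V^{j-1}}\sum_C\Big|\PP_z[z\in Z,\ c_j(x,z)=C]-\nu(c_{j-1}(x),C)\Big|\leq\alpha .
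$$
We call $\calP$ \emph{$(m,\alpha)$-smooth} if every partition $\mathcal Z$ of $V$ into at most $2^m/\alpha$ sets satisfies
$$
\sum_{C\in\calP_2}\ \sum_{Z,Z'\in\mathcal Z}\big|\E\,\one_{Z\times Z'}(\one_C-d_C\one_{K(C)})\big|\leq\alpha .
$$
\end{definition}

\begin{lemma}\label{lem:coherent}
Let $\e\leq1/2$ and let $\calP$ be $(\e,\Psi)$-regular for $H$. Then $\calP$ is $5\e$-coherent for $H$, and it is $(m,5\e)$-smooth whenever $16^m\leq\Psi(|\calP|/\e)$.
\end{lemma}
\begin{proof}
Fix $j,i,Z$. Let $C$ be a cell of $\calP_j$, or a polyad if $j=k$, and put $B=C_{[j]\setminus\{i\}}$. Given $X\subseteq V^{j-1}$, apply Lemma \ref{lem:count} to the factors $f_{C_I}$ with $i\in I$ and $2\leq|I|\leq k-1$, taking $u=\one_{X\cap B}(x)\one_{Z\cap C_{\{i\}}}(z)$. We obtain a number $\nu_C$, independent of $X$, with
$$
\big|\E_x\one_X(x)\big(\PP_z[z\in Z,(x,z)\in C]-\nu_C\one_B(x)\big)\big|\leq2^k\xi .
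$$
So the function in parentheses has $L^1$-norm at most $2^{k+1}\xi$. By \eqref{eq:xi}, these norms sum to at most $\e$, which settles $j<k$. For $j=k$, split $\nu_C$ in the proportions $d_H(C)$ and $1-d_H(C)$. Since $X\times Z$ is a cylinder intersection, each of the two values of $H$ costs a further $2\cut{(H-d_H(C))\one_C}$. By (R2) this adds at most $4\e$.

Finally, by (R1), the sum in the definition of smoothness is at most $4^m\e^{-2}\xi\leq\e^{-2}\xi^{1/2}\leq\e$.
\end{proof}

\subsection{Set systems, codes and entropy}\label{ss:facts}

A family of subsets of $[N]$ of VC-dimension $d$ has at most $(N+1)^d$ members, by the Sauer--Shelah lemma. If its members differ pairwise in more than $\gamma N$ elements, it has $O_d(\gamma^{-d})$ members (Haussler \cite{Hau}). For all $p,d$ there is $c>0$ such that a subset of $[n]^p$ containing no product of $d$-element sets has size $O(n^{p-c})$ (Erd\H os \cite{Erd}).

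By the Gilbert--Varshamov bound, there are binary codes of length $N$, relative distance $1/4$ and size at least $2^{3N/16}$. Hence for $n\geq3$ we may fix
$$
\Enc_n:\{0,1\}^{2^n+3}\times\{0,1\}^{n+3}\to\{0,1\}
$$
with $\PP_u[\Enc_n(\sigma,u)\neq\Enc_n(\sigma',u)]\geq1/4$ for all $\sigma\neq\sigma'$. A shorter first argument is padded with zeros.

We write $\Ent$ for entropy, $\mathrm I$ for mutual information and $h$ for the binary entropy function. A bit $\phi$ is determined by $X$ with error $\Ent(\phi\mid X)$. By Pinsker's inequality, the mean total variation distance between the law of $\phi$ given $(X,Y)$ and its law given $X$ is at most $\mathrm I(\phi;Y\mid X)^{1/2}$. Lastly, if $\phi$ takes at most $2^n$ values and $X$ determines $Y$ with error $\beta\leq1/2$, then
\begin{equation}\label{eq:ent}
\Ent(\phi\mid X)\leq\Ent(\phi\mid Y)+h(\beta)+\beta n.
\end{equation}
To see this, reveal whether the prediction of $Y$ is correct, at a cost of at most $h(\beta)$, and bound the entropy by $n$ when it is not.

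\section{A structure theorem for properties of rank $r$}\label{sec:upper}

In this section we approximate the members of $\calH$ by $r$-ary relations, regularize those relations, and deduce the general upper bounds.

\begin{proposition}\label{prop:arity}
Suppose $\calH$ has rank $r<k$. There is $C$ such that for all $\gamma\leq1/2$ and all sufficiently large $H\in\calH$, there is $\phi:V^r\to\{0,1\}^m$ with $m\leq\gamma^{-C}$ for which $(\phi(x_I))_{|I|=r}$ determines $H(x)$ with error $\gamma$.
\end{proposition}
\begin{proof}
Let $p=r+1$. Choose $F:[d]^p\to\{0,1\}$ whose extension to $[d]^k$ by dummy coordinates is not realized. Pick independent random vertices $v^i_t$ for $i\in[k]$ and $t\geq0$, and let $X_a=H(v^1_{a_1},\dots,v^k_{a_k})$. An \emph{$n$-slice} is a subarray with $n$ indices in each of $p$ directions and one index in every other direction. All $n$-slices have the same distribution.

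Suppose a $d$-slice equals $F$ with probability $\beta$. By $k-p$ applications of Jensen's inequality, $(X_a)_{a\in[d]^k}$ equals the extension of $F$ with probability at least $\beta^{d^{k-p}}$. This event requires a repeated vertex, so $\beta=o(1)$ as $|V|\to\infty$. Thus for fixed $n$, an $n$-slice $Y$ contains no copy of $F$ with probability $1-o(1)$.

The arrays on $[n]^p$ with no copy of $F$ shatter no product of $d$-element sets. By the theorems of Erd\H os and Sauer--Shelah, there are $2^{O(n^{p-2c}\log n)}$ of them for some $c>0$. Hence $\Ent(Y)\leq n^{p-c}$ once $n$ exceeds a constant and $H$ is large. By the chain rule and symmetry, each entry of $Y$ has entropy at most $n^{-c}$ given the others. So it is determined by the others with error $n^{-c}$.

The \emph{weight} of $X_a$ is the number of zero coordinates of $a$. We show by induction on $j\geq r$ that every entry of weight at most $j$ is determined with error $\gamma$ by $\gamma^{-O(1)}$ entries of weight at most $r$. This is trivial for $j=r$. Given an entry of weight $j>r$, let $p$ of its zero coordinates range over $\{0,\dots,n-1\}$. All other entries of this slice have smaller weight, and for some $n=\gamma^{-O(1)}$ they determine ours with error $\gamma/2$. Apply the induction hypothesis to each of them with error $\gamma/(2n^p)$.

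Now take $a=(0,\dots,0)$, and by averaging fix all $v^i_t$ with $t\geq1$ without increasing the error. Each entry of weight at most $r$ becomes a function of $r$ of the vertices $v^1_0,\dots,v^k_0$. These functions are the coordinates of $\phi$.
\end{proof}

\begin{definition}
A \emph{labeling of order $r$} is a sequence $\omega$ of maps $\omega_j:V^j\to[M_j]$, $j\in[r]$. It is \emph{$(M,\eta)$-uniform} if $M_j\leq M$ and $\cut{\one_{\omega_j=a}-1/M_j}\leq\eta$ for all $j$ and $a$. For a tuple $x$, let $\omega[x]$ be the list of labels of its nonempty subtuples of length at most $r$.
\end{definition}

\begin{proposition}\label{prop:ral}
Let $\Lambda:\N\to\N$ be nondecreasing with $\Lambda(M)\geq M$. For each $r\geq1$ there is a nondecreasing function $R_r$ with the following property. If $n\geq2$, $|\Sigma|\leq2^n$ and $V$ is sufficiently large, then for every $\phi:V^r\to\Sigma$ there are $n\leq M\leq R_r(n)$ and an $(M,1/\Lambda(M))$-uniform labeling $\omega$ of order $r$ such that $\omega[x]$ determines $\phi(x)$ with error $1/n$.

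If $r\geq2$ and $\Lambda$ is bounded by a fixed iterate of $A_1$, then $R_r(n)\leq A_r(O(n^3))$.
\end{proposition}
\begin{proof}
Put $M_*=3n2^n$. For $r=1$, sort $V$ by the value of $\phi$ and cut it into $M=M_*$ nearly equal intervals. Then $\phi$ is nonconstant on at most $2^n$ of them, which suffices.

Let $r\geq2$ and $\kappa=1/(9n^2)$. We maintain an integer $M\geq M_*$ and an $(M,1/\Lambda(M))$-uniform labeling $\omega$ of order $r-1$. We start with $M=M_*$ and one label at each level.

In each round, let $X=\omega[x]$ for a random $x\in V^r$, and let $\eta=1/(2\Lambda(M))$. Greedily choose cylinder intersections $S_1,\dots,S_p$ until $Y=(X,\one_{S_1},\dots,\one_{S_p})$ satisfies
\begin{equation}\label{eq:weak}
\mathrm I(\phi;\one_S\mid Y)\leq\eta^2\quad\text{for every cylinder intersection }S.
\end{equation}
Since $\Ent(\phi)\leq n$, we have $p\leq n/\eta^2$. Stop if $\mathrm I(\phi;Y\mid X)\leq\kappa$.

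Otherwise, for $y\in V^{r-1}$ let $\phi'(y)$ record $\omega[y]$ and the membership of $y$ in the $rp$ sets defining $S_1,\dots,S_p$. Then $Y$ is a function of $(\phi'(x_I))_{|I|=r-1}$. Let $n'=\Lambda(M)^{C}$, with $C=C(r)$ so large that $\phi'$ takes at most $2^{n'}$ values and $h(r/n')+rn/n'\leq\kappa/2$. Apply the induction hypothesis to $\phi'$ and $n'$, obtaining a new pair $(M',\omega')$. Then $X'=\omega'[x]$ determines $Y$ with error $r/n'$, so \eqref{eq:ent} gives
$$
\Ent(\phi\mid X')\leq\Ent(\phi\mid Y)+\kappa/2\leq\Ent(\phi\mid X)-\kappa/2.
$$
The process therefore stops after at most $18n^3$ replacements.

It remains to define $\omega_r$. For each value of $X$, choose $\tau_X:[M_*]\to\Sigma$ such that, for uniform $a$, the law of $\tau_X(a)$ is within total variation $|\Sigma|/M_*\leq1/(3n)$ of the law of $\phi$ given $X$. For each value of $Y$, couple a uniform $a\in[M_*]$ with a sample $\sigma$ from the law of $\phi$ given $Y$, minimizing $\PP[\tau_X(a)\neq\sigma]$. By Pinsker's inequality, this probability averages to at most $1/(3n)+\sqrt\kappa=2/(3n)$. Let $u_a(x)$ be the probability of $a$ given $\sigma=\phi(x)$, in the coupling for $Y(x)$. Set $\omega_r(x)=a$ with probability $u_a(x)$, independently for each $x$. With probability $1-o(1)$, the prediction $\tau_X(\omega_r(x))$ of $\phi(x)$ has error at most $1/n$.

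We have $\E[u_a\mid Y]=1/M_*$, and $u_a$ is a $[0,1]$-valued function of $(\phi,Y)$. By \eqref{eq:weak} and Pinsker's inequality, every cylinder intersection $S$ satisfies
$$
|\E(u_a-1/M_*)\one_S|\leq\E\big|\E[u_a\mid Y,\one_S]-\E[u_a\mid Y]\big|\leq\eta .
$$
By Lemma \ref{lem:random}(a), the extended labeling is $(M,2\eta)$-uniform with probability $1-o(1)$, as required.

For the last assertion, $R_1$ is bounded by a fixed iterate of $A_1$. If $R_{r-1}$ is bounded by a fixed iterate of $A_{r-1}$, then each round replaces $M$ by at most $A_{r-1}^{(O(1))}(M)$. So $R_r(n)\leq A_{r-1}^{(O(n^3))}(n)\leq A_r(O(n^3))$. This is in turn bounded by a fixed iterate of $A_r$.
\end{proof}

Let $\Lambda_0(M)=2M^{2^k}\Psi(M^2)$, which is bounded by a fixed iterate of $A_1$.

\begin{lemma}\label{lem:convert}
Let $r\in[k]$, $\e\leq1/2$ and $M\geq1/\e$. Let $\omega$ be an $(M,1/\Lambda_0(M))$-uniform labeling of order $r$, and let $\pi:V^r\to[\ell]$ be such that $\pi(y)$ is a function of $\omega[y]$. Suppose the values of $\omega_1,\dots,\omega_{r-1},\pi$ on the subtuples of $x$ determine $H(x)$ with error $\e/4$. Then $H$ has an $(\e,\Psi)$-regular decomposition with $|\calP|\leq M$, with $\ell_j(\calP)=1$ for $j>r$, and with $\ell_r(\calP)\leq\ell$ if $r<k$.
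\end{lemma}
\begin{proof}
Partition each $V^j$ according to the values of $\omega_1,\dots,\omega_{r-1},\pi$ on subtuples. For $j>r$, the cells are the polyads. For $j\leq r$, the cells in a polyad $K$ are of the form $K\cap\{\omega_j\in B\}$ for disjoint sets $B\subseteq[M_j]$. This gives the size bounds.

Put $\eta=1/\Lambda_0(M)$. Polyads are cylinder intersections, so $\cut{(\one_{\omega_j\in B}-|B|/M_j)\one_K}\leq|B|\eta$. For any function $g$ and constant $d$, replacing $d$ by the average of $g$ on $K$ at most doubles $\cut{(g-d)\one_K}$. So the sum in (R1) is at most $2M^{2^k}\eta=1/\Psi(M^2)\leq1/\Psi(|\calP|/\e)$.

On each polyad in $V^k$, the prediction of $H$ is constant if $r<k$, and has the form $\one_{\omega_k\in B}$ if $r=k$. So the sum in (R2) is at most $2(\e/4+M^{2^k}\eta)\leq\e$.
\end{proof}

\begin{corollary}\label{cor:upper}
If $\calH$ has rank $r$ and $\e\leq1/2$, then every sufficiently large $H\in\calH$ has an $(\e,\Psi)$-regular decomposition with $|\calP|\leq A_r(\e^{-O(1)})$, with $\ell_j(\calP)=1$ for $j>r$, and with $\ell_r(\calP)\leq2^{\e^{-O(1)}}$ if $r<k$.
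\end{corollary}
\begin{proof}
If $r=k$, take $\phi=H$ and $m=1$. Otherwise take $\phi$ and $m$ from Proposition \ref{prop:arity} with $\gamma=\e/8$. Apply Proposition \ref{prop:ral} with $\Lambda_0$ and $n=\max\{m,\lceil2^{k+3}/\e\rceil\}$, recalling that $R_1(n)=3n2^n$. Then apply Lemma \ref{lem:convert} with $\pi$ the prediction of $\phi$.
\end{proof}

\section{A lower bound construction}\label{sec:lower}

This section proves the following.

\begin{proposition}\label{prop:lower}
If $\calH$ has rank $r$ and $j<r$, then $L^j_{\calH}(\e,\Psi)\geq A_r(c\e^{-1/3})$ for all small $\e$, where $c=c(k)>0$.
\end{proposition}

Each vertex will carry a long string of bits, and the hypergraph will contain encoded messages. A decomposition which can read the first $n$ bits of a vertex can decode a message attached to $(r-1)$-tuples. That message contains many encoded messages attached to $(r-2)$-tuples, and so on down to single vertices, where the messages are further bits of their strings. Decoding corrects the errors in the bits already read. So the error depends only on the arity of a message, and not on the number of messages decoded before it.

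\subsection{Setup}
Fix $2\leq r\leq k$ and a small $\alpha>0$. For a small constant $c_0=c_0(k)$, put
$$
n_0=5k,\quad s=\lfloor c_0\alpha^{-1/3}\rfloor,\quad q=\lfloor s/(10k)\rfloor,\quad b=s2^{n_0+3},\quad\delta=k^kb\alpha .
$$
Let $p_r=1/s$, and let $p_j=1$ for $j\neq r$. Define $\eta_k=\delta$ and $\eta_{j-1}=32\eta_j/p_j$. Then $\eta_1=O_k(s^2\alpha)$, so for small $c_0$ and $\alpha$ we have
\begin{equation}\label{eq:params}
\eta_1\leq\frac1{16s}\quad\text{and}\quad 8ks\leq b\leq\frac1\alpha\leq2^q.
\end{equation}

Let $V$ be the disjoint union of sets $U_1,\dots,U_k$ of the same large size. Give each vertex a \emph{tag} $a(v)\in\mathbb{Z}_s$ and a string $w(v)\in\{0,1\}^N$, with $(a,w)$ exactly uniform on each $U_i$. Let $w_n(v)$ be the first $n+3$ bits of $w(v)$. Only finitely many values of $n$ will occur, and $N$ is taken large enough for all of them. The \emph{color} of $v$ is $(a(v),w_{n_0}(v))$, so there are $b$ colors.

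We use only index sets $I$ with $I\subseteq[r]$ or $I=[j]$ for some $j$. The \emph{windows} of $U_{[r]}$ are the $s$ sets $W_t=\{x:\sum_ia(x_i)=t\}$, $t\in\mathbb{Z}_s$. For $I\neq[r]$, the only window of $U_I$ is $U_I$ itself. In both cases, each fiber $\{z\in U_i:(x,z)\in W\}$ of a window has density $p_{|I|}$, and $w$ is uniform on it.

We will choose a \emph{master list} of at most $s$ Boolean functions on $U_{[r]}$. Let $F:U_{[r]}\to\{0,1\}$ agree with the $t$-th of them on $W_t$. Since $\calH$ is hereditary of rank $r$, there is $H\in\calH$ with vertex set $V$ and $H(x)=F(x_{[r]})$ on $U_{[k]}$.

Let $\calP$ be any $\alpha$-coherent decomposition for $H$. For $x\in U_I$, let $c_I(x)$ consist of $c_{|I|}(x)$ and the colors of the entries of $x$. Let $i\in I$ and $J=I\setminus\{i\}\neq\emptyset$. Applying coherence to each color class $Z\subseteq U_i$ and rescaling, we get a function $\nu$ with
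\begin{equation}\label{eq:coh}
\E_{x\in U_J}\Delta(x)\leq\delta,\quad\text{where}\quad\Delta(x)=\sum_C\Big|\PP_{z\in U_i}[c_I(x,z)=C]-\nu(c_J(x),C)\Big|.
\end{equation}

\begin{definition}
A function on $U_I$ is \emph{known} if $c_I$ determines it with error $\eta_{|I|}$. It is \emph{available} if it agrees on some window with a known function. We say $I$ has \emph{depth $n$} if $w_n$ is known on $U_i$ for every $i\in I$.
\end{definition}

Every $I$ has depth $n_0$, and depth $n$ implies every smaller depth.

\subsection{Decoding}

\begin{lemma}\label{lem:decode}
Let $i\in I$ and $J=I\setminus\{i\}\neq\emptyset$, and suppose $\{i\}$ has depth $n$. Let $e$ be a function with $\PP_u[e(\sigma,u)\neq e(\sigma',u)]\geq1/4$ for all $\sigma\neq\sigma'$, where $u\in\{0,1\}^{n+3}$. If $g(x,z)=e(\phi(x),w_n(z))$ is available on $U_I$, then $\phi$ is known on $U_J$.
\end{lemma}
\begin{proof}
Let $j=|I|$ and $p=p_j$. There are a window $W$ and a function $\hat g$ of $c_I$ such that $\Gamma(x)=\PP_z[(x,z)\in W,\ \hat g\neq g]$ has mean at most $\eta_j$. Let $\hat w(z)$ be the prediction of $w_n(z)$. For each $\sigma$, the event
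$$
(x,z)\in W\quad\text{and}\quad\hat g(x,z)\neq e(\sigma,\hat w(z))
$$
depends only on $c_I(x,z)$. Let $B_\sigma$ be the set of values of $c_I$ for which it holds. Define the \emph{score} of $\sigma$ to be $\sum_{C\in B_\sigma}\nu(c_J(x),C)$. This depends on $x$ only through $c_J(x)$, and it is within $\Delta(x)+\Gamma(x)+\eta_1$ of
$$
\PP_z\big[(x,z)\in W,\ e(\phi(x),w_n(z))\neq e(\sigma,w_n(z))\big].
$$
This probability is $0$ for $\sigma=\phi(x)$ and at least $p/4$ otherwise. By \eqref{eq:params}, $\eta_1\leq p/16$. So $\phi(x)$ is the unique minimizer of the score whenever $\Delta(x)+\Gamma(x)<p/16$. By \eqref{eq:coh} and Markov's inequality, this fails with probability at most $16(\delta+\eta_j)/p\leq\eta_{j-1}$.
\end{proof}

Taking $e(\sigma,u)=\sigma$ and $n=n_0$ shows that a known function stays known when a variable on which it does not depend is dropped. Since $H$ is known on $U_{[k]}$, it follows that $F$ is known on $U_{[r]}$. Thus \emph{every function on the master list is available}.

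The next lemma is the source of the dependence on $\Psi$. Inner products are taken modulo $2$.

\begin{lemma}\label{lem:ip}
Suppose $|I|=2$, $m\geq n_0$, and $\calP$ is $(m,\alpha)$-smooth. If $g(x,z)=\langle w_m(x),w_m(z)\rangle$ is available on $U_I$, then $I$ has depth $m$.
\end{lemma}
\begin{proof}
Take a window $W$ and a Boolean prediction $\hat g$ as in the previous proof. Write $\hat g(x,z)=G(C,x,z)$, where $C$ is the cell of $(x,z)$ and $G$ depends on $x,z$ only through their colors. Let $D(x,z)=\sum_Cd_CG(C,x,z)$, summing over the cells in the polyad of $(x,z)$. Then $D$ is $[0,1]$-valued and depends only on the cells and colors of the vertices $x$ and $z$.

Partition $V$ according to the part $U_i$, the tag and $w_m$. There are $8ks2^m\leq2^m/\alpha$ classes. On a product of two classes, $g$, $\one_W$ and the colors are constant. On this product, $|g-D|-|g-\hat g|$ equals, up to a fixed sign,
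$$
\hat g-D=\sum_CG(C,x,z)(\one_C-d_C\one_{K(C)}).
$$
Smoothness therefore gives $\E_{U_I}\one_W|g-D|\leq\eta_2+k^2\alpha\leq2\eta_2$.

Give $u\in\{0,1\}^{m+3}$ the score $\E_z\one_W(x,z)|\langle u,w_m(z)\rangle-D(x,z)|$. It depends on $x$ only through its cell and color. The scores of two distinct strings sum to at least $p_2/2$. So $w_m(x)$ is the unique minimizer if its score is below $p_2/4$. This fails with probability at most $8\eta_2/p_2\leq\eta_1$. The same argument applies to $z$.
\end{proof}

\subsection{Iterating}

\begin{lemma}\label{lem:lists}
For $I\subseteq[r]$ with $|I|=j\geq2$ and $n\geq n_0$, there is a list $\calG(I,n)$ of at most $5k$ Boolean functions on $U_I$, independent of $H$ and $\calP$, with the following property. If $\calP$ is $(\alpha/5,\Psi)$-regular, $I$ has depth $n$, and all members of $\calG(I,n)$ are available, then $I$ has depth $A_{j-1}(n)$.

There is also a list $\calG'(I,n)$ of $j$ functions for which the same holds with $\Ack_{j-1}$ in place of $A_{j-1}$, assuming only that $\calP$ is $\alpha$-coherent.
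\end{lemma}

Let $\calG(I,n,t)$ be the concatenation of the lists $\calG(I,A_{j-1}^{(u)}(n))$ for $0\leq u<t$. Repeated use of the lemma shows that this list raises the depth from $n$ to $A_{j-1}^{(t)}(n)\geq A_j(t)$. Define $\calG'(I,n,t)$ analogously.

\begin{proof}
We use induction on $j$. For $j=2$, let $\calG'(I,n)$ consist of
$$
\Enc_n(w_{2^n}(x),w_n(z))\quad\text{and}\quad\Enc_n(w_{2^n}(z),w_n(x)).
$$
By Lemma \ref{lem:decode}, these raise the depth from $n$ to $2^n$.

Put $m=\lfloor\frac14\log\Psi(2^n)\rfloor\geq n$. Let $\calG(I,n)$ consist of $\langle w_m(x),w_m(z)\rangle$ and the four members of $\calG'(I,m,2)$. Suppose $I$ has depth $n$. Then a function with at most $b|\calP|$ values predicts the uniform string $w_n$ with probability at least $1/2$. Hence $|\calP|/\alpha\geq b|\calP|\geq2^n$, and $\calP$ is $(m,\alpha)$-smooth by Lemma \ref{lem:coherent}. By Lemma \ref{lem:ip}, $I$ has depth $m$. It therefore has depth $2^{2^m}\geq2^{4m+4}\geq A_1(n)$.

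Now let $j\geq3$. For $i\in I$, let $\phi_i(x)$ be the string of values at $x\in U_{I\setminus\{i\}}$ of the members of $\calG(I\setminus\{i\},n,n)$. It has at most $5kn\leq2^n$ bits. Let $\calG(I,n)$ consist of the $j$ functions
$$
\Enc_n(\phi_i(x),w_n(z)),\qquad x\in U_{I\setminus\{i\}},\ z\in U_i.
$$
By Lemma \ref{lem:decode}, each $\phi_i$ is known. So all members of $\calG(I\setminus\{i\},n,n)$ are known, and by induction $I\setminus\{i\}$ has depth $A_{j-1}(n)$. These sets cover $I$. The list $\calG'(I,n)$ is constructed from the primed lists in the same way.
\end{proof}

To pass from depth to the number of cells at level $j$, we make the decomposition decode a random function of $j$-tuples.

\begin{lemma}\label{lem:force}
Fix $j<r$, $n\geq1/\alpha$ and $T$. If $V$ is sufficiently large, there is a Boolean function $g_{j,n}$ on $U_{[r]}$ with the following property. If $|\calP|\leq T$, $[r]$ has depth $n$, and $g_{j,n}$ is available, then $\ell_j(\calP)\geq n$.
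\end{lemma}
\begin{proof}
Choose $\rho:U_{[j]}\to\{0,1\}^n$ as in Lemma \ref{lem:random}(b), with $Q=T^{2^k}$. Let $g_{j,n}(x)=\Enc_n(\rho(x_{[j]}),w_n(x_r))$. By Lemma \ref{lem:decode}, after dropping the variables $x_{j+1},\dots,x_{r-1}$, the function $\rho$ is known. On each polyad, its prediction takes at most $b^j\ell_j(\calP)$ values. Since $\eta_j\leq1/16$, we get $b^j\ell_j(\calP)\geq2^{n-1}$. As $b\leq n$ and $n$ is large, $\ell_j(\calP)\geq n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $\alpha=5\e$ and $n=A_r(q)\geq1/\alpha$. Given $T$, take $V$ arbitrarily large. Let the master list consist of $\calG([r],n_0,q)$ and $g_{j,n}$. It has at most $5kq+1\leq s$ members. Any $(\e,\Psi)$-regular $\calP$ is $\alpha$-coherent by Lemma \ref{lem:coherent}. By Lemma \ref{lem:lists}, $[r]$ has depth $n$. If $|\calP|\leq T$, then $\ell_j(\calP)\geq A_r(q)$ by Lemma \ref{lem:force}.
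\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

What remains is the level $j=r$, so we assume in the next two subsections that $\calH$ has rank $r<k$. The strategy is as follows.

\medskip
\noindent\underline{Step 1}: Associate to $\calH$ a class $\calM$ of $0/1$ matrices, whose rows are the possible roles of an $r$-tuple once the roles of its proper subtuples are fixed.

\medskip
\noindent\underline{Step 2}: Show that $L^r_{\calH}$ is large if a matrix in $\calM$ has many rows distinguished by few columns.

\medskip
\noindent\underline{Step 3}: Show that $L^r_{\calH}$ is small if no matrix in $\calM$ has many rows which are far apart.
\medskip

\subsection{Accomplishing Steps 1 and 2}

Below, $J$ ranges over the subsets of $[k]$ with $1\leq|J|\leq r$.

\begin{definition}
A \emph{template} is a function $f:\prod_J\Sigma_J\to\{0,1\}$, where the $\Sigma_J$ are finite nonempty alphabets. A \emph{blowup} of $f$ is an array $a\mapsto f((\lambda_J(a_J))_J)$ on $[n]^k$, where the maps $\lambda_J:[n]^J\to\Sigma_J$ are arbitrary. We call $f$ \emph{allowed} if $\calH$ realizes all its blowups.

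Given $I\subseteq[k]$ of size $r$ and $\theta\in\prod_{J\subsetneq I}\Sigma_J$, substituting $\theta$ into $f$ leaves a matrix $f_{I,\theta}$. Its rows are indexed by $\Sigma_I$ and its columns by $\prod_{J\not\subseteq I}\Sigma_J$. Let $\calM$ be the class of all such matrices with $f$ allowed. The \emph{distance} between two rows is the fraction of columns on which they differ.
\end{definition}

\begin{proposition}\label{prop:critlower}
Suppose a matrix in $\calM$ has $m$ rows which are pairwise distinct on some set of $t$ columns. Put $B=t^{2^k}$. Then $L^r_{\calH}(\e,\Psi)\geq m/3$ whenever $\e\leq1/(256k^kB^3)$.
\end{proposition}
\begin{proof}
Let the matrix be $f_{I,\theta}$. Restrict each alphabet to the symbols occurring in $\theta$, in the $m$ rows, or in the $t$ columns. The template remains allowed. We regard it as a matrix with $m$ distinct rows and at most $B$ columns.

Take large disjoint sets $U_1,\dots,U_k$ of equal size, and random maps $\lambda_J:U_J\to\Sigma_J$. For $x\in U_{[k]}$, let $\kappa(x)=(\lambda_J(x_J))_{J\not\subseteq I}$ be its column. Let $N=8B^2$, and pick $x\in U_I$ and $y^1,\dots,y^N\in U_{[k]\setminus I}$ independently. If the $y^i$ share no vertex, the columns $\kappa(x,y^i)$ are independent and uniform over the choice of the maps. So they miss some column with probability at most $Be^{-8B}+o(1)\leq1/8$. By Markov's inequality, we can fix the maps so that
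\begin{enumerate}[(i)]
\item the $\kappa(x,y^i)$ include every column with probability at least $3/4$, and
\item $\lambda_I$ satisfies the conclusion of Lemma \ref{lem:random}(b), for $Q$ large in terms of $k$, $B$ and a given $T$.
\end{enumerate}
Let $H\in\calH$ realize this blowup on $V=\bigcup U_i$. Let $\calP$ be $(\e,\Psi)$-regular for $H$, with $|\calP|\leq T$.

\begin{claim}
For $x\in U_{[k]}$, the cells of the subtuples of length at most $r$ determine $H(x)$ with error $8Bk^k\e$.
\end{claim}
\begin{proof}
The level sets of $(\kappa,H)$ partition $U_{[k]}$ into at most $2B$ sets $S$. Each $\one_S$ is a product of Boolean functions of at most $r<k$ variables, so $S$ is a cylinder intersection in $V^k$. Let $D(x)$ be the density of $H$ on the polyad of $x$. By (R2), $|\E(H-D)\one_S|\leq\e$.

For a polyad $K\subseteq V^k$, let $K'=\{x:x_J\in K_J\text{ for all }|J|\leq r\}$. Apply Lemma \ref{lem:count} to the factors of $\one_K$ of arity greater than $r$. For some number $p_K$, this gives
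$$
|\PP[S\cap K]-p_K\PP[S\cap K']|\leq2^k\xi\quad\text{and}\quad|\PP[K]-p_K\PP[K']|\leq2^k\xi .
$$
Hence $\PP[S\cap K]$ is within $2^{k+1}\xi$ of $\PP[S\cap K']\PP[K]/\PP[K']$. Let $D'$ be obtained by averaging $D$ over each of the sets $K'$. By \eqref{eq:xi}, $|\E(D-D')\one_S|\leq\e$. Since $H-D'$ has constant sign on each $S$, we conclude that $\E\one_{U_{[k]}}|H-D'|\leq4B\e$. Now round $D'$ to the nearest integer, and use $\PP[U_{[k]}]=k^{-k}$.
\end{proof}

Since $8Bk^k\e N\leq1/4$, with probability at least $1/2$ all columns occur and all the values $H(x,y^i)$ are predicted correctly. In this event the row $\lambda_I(x)$ can be read off. Fix $y^1,\dots,y^N$ for which this happens for at least half of all $x\in U_I$.

The resulting prediction of $\lambda_I(x)$ uses the cell $c_r(x)$. It also uses the cells and symbols of the tuples $(x,y^i)_J$ with $J\neq I$. Since $|J|\leq r$, each of these depends on a proper subtuple of $x$. Their common level sets, intersected with the polyads, partition $U_I$ into at most $Q$ cylinder intersections. On each of these the prediction takes at most $\ell_r(\calP)$ values. By (ii), $1/2\leq\ell_r(\calP)/m+o(1)$.
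\end{proof}

\subsection{Accomplishing Step 3}

\begin{proposition}\label{prop:critupper}
Let $\e\leq1/2$, $\gamma=\e/2^{k+6}$ and $\ell\geq1$. If no matrix in $\calM$ has $\ell+1$ rows at pairwise distance greater than $\gamma$, then $L^r_{\calH}(\e,\Psi)\leq\ell^{2^k}$.
\end{proposition}
\begin{proof}
Let $\beta=\gamma^\ell/2$, and let $N$ be large in terms of $k,\ell,\gamma$. There are finitely many templates with all alphabets equal to $[N]$. So there is $n$ such that each of them is either allowed or has an unrealized blowup on $[n]^k$. Let
$$
\zeta=\min\{\e/16,\ \beta/(2n^kN^{2^k})\},
$$
and let $\Lambda\geq\Lambda_0$ grow sufficiently fast in terms of these parameters.

Let $H\in\calH$ be large. Propositions \ref{prop:arity} and \ref{prop:ral} give $M\geq1/\e$, bounded independently of $H$, an $(M,\eta)$-uniform labeling $\omega$ of order $r$ with $\eta=1/\Lambda(M)$, and a template $f$ with alphabets $\Sigma_J=[M_{|J|}]$, such that
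$$
\PP[H(x)\neq f(\omega[x])]\leq\zeta.
$$
The template $f$ need not be allowed, but a sample of it usually is. Choose independent random maps $g_J:[N]\to\Sigma_J$, and let $f'$ be the template with alphabets $[N]$ obtained by composing $f$ with them.

\begin{claim}
With probability at least $1-\beta$, the template $f'$ is allowed.
\end{claim}
\begin{proof}
Let $p=\prod_J|\Sigma_J|^{-1}$. Call $\sigma\in\prod_J\Sigma_J$ \emph{bad} if $\PP[\omega[x]=\sigma,\ H(x)\neq f(\sigma)]>p/(2n^k)$. At most a $2n^k\zeta$ fraction of all $\sigma$ are bad. So with probability at least $1-\beta$, no element of $\prod_Jg_J([N])$ is bad. Assume this holds. Consider a blowup of $f'$ on $[n]^k$, viewed as the blowup of $f$ given by maps $\lambda_J:[n]^J\to g_J([N])$.

Pick independent random vertices $v^i_t$ for $i\in[k]$ and $t\in[n]$. Let $\Omega$ be the event that $(v^i_{a_i})_{i\in J}$ has label $\lambda_J(a_J)$ for all $J$ and $a_J$. By Lemma \ref{lem:count}, $\PP[\Omega]=Q+O_{k,n}(\eta)$, where $Q=\prod_J|\Sigma_J|^{-n^{|J|}}$.

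Fix $a\in[n]^k$. Put $v_a=(v^1_{a_1},\dots,v^k_{a_k})$ and $\sigma=(\lambda_J(a_J))_J$. Apply Lemma \ref{lem:count} to the label conditions not contained in $v_a$, with $u$ the indicator that $\omega[v_a]=\sigma$ and $H(v_a)\neq f(\sigma)$. Since $\sigma$ is not bad,
$$
\PP[\Omega\text{ and }H(v_a)\neq f(\sigma)]\leq\frac Qp\cdot\frac p{2n^k}+O_{k,n}(\eta).
$$
By the choice of $\Lambda$, with probability at least $Q/4$ the event $\Omega$ holds and $H$ agrees with the blowup at every $a$. For large $H$, this exceeds the probability of a repeated vertex. So the blowup is realized, and $f'$ is allowed by the choice of $n$.
\end{proof}

Fix $I$ of size $r$. Let $\theta=(g_J(1))_{J\subsetneq I}$, and let $u_i=g_I(i)$ for $i\in[\ell+1]$. Given these, the distance between rows $i$ and $i'$ of $f'_{I,(1,\dots,1)}$ has mean equal to the distance between $u_i$ and $u_{i'}$ in $f_{I,\theta}$. Its variance is at most $2^k/N$, because two sampled columns are independent unless they share an index. By Chebyshev's inequality, with probability at least $1-\beta$ all these distances are within $\gamma$ of their means. By the claim and the hypothesis, the rows $u_1,\dots,u_{\ell+1}$ of $f_{I,\theta}$ are therefore pairwise more than $2\gamma$ apart with probability at most $2\beta$.

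For each $\theta$, choose at most $\ell$ rows of $f_{I,\theta}$ as \emph{centers}, minimizing the fraction $\mu(\theta)$ of rows at distance more than $2\gamma$ from all of them. Exposing the $u_i$ one at a time shows that, given $\theta$, they are pairwise more than $2\gamma$ apart with probability at least $\mu(\theta)^\ell$. Hence $\E\mu(\theta)\leq(2\beta)^{1/\ell}=\gamma$. Let $\pi_I(\theta,u)\in[\ell]$ index a center nearest to $u$. For random $\theta$ and $u$, the mean distance from $u$ to its center is at most $3\gamma$.

Take a uniform $\sigma\in\prod_J\Sigma_J$. For each $I$ of size $r$ in turn, replace $\sigma_I$ by a uniform symbol with the same value of $\pi_I((\sigma_J)_{J\subsetneq I},\cdot)$. Each step preserves the uniform distribution. At each step the column is uniform and independent of $\theta$ and the two rows, so $f$ changes with probability at most $6\gamma$. The final tuple can be sampled knowing only the symbols $\sigma_J$ with $|J|<r$ and the values of the $\pi_I$. These data therefore determine $f(\sigma)$ with error $6\gamma2^k\leq\e/8$.

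By Lemma \ref{lem:count} and the choice of $\Lambda$, the law of $\omega[x]$ is within total variation $\e/16$ of uniform. For $y\in V^r$, let $\pi(y)=(\pi_I(\omega[y]))_{|I|=r}$, identifying each $I$ with $[r]$ in increasing order. Then $\pi$ takes at most $\ell^{2^k}$ values, and the hypothesis of Lemma \ref{lem:convert} holds with error $\e/8+\e/16+\zeta\leq\e/4$. That lemma finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Parts (1) and (3) follow from Corollary \ref{cor:upper} and Proposition \ref{prop:lower}. For (2), there are three cases. By the VC-dimension of a matrix we mean that of its family of rows.

\begin{enumerate}[(a)]
\item \emph{The matrices in $\calM$ have boundedly many distinct rows.} Then $L^r_{\calH}$ is bounded, by Proposition \ref{prop:critupper}. Being monotone in $\e$, it is eventually constant.
\item \emph{The number of distinct rows is unbounded, but the VC-dimension is bounded.} Haussler's lemma and Proposition \ref{prop:critupper} give $L^r_{\calH}\leq\e^{-O(1)}$. Any $m$ distinct rows are distinguished by at most $m$ columns, so Proposition \ref{prop:critlower} gives $L^r_{\calH}\geq\e^{-\Omega(1)}$.
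\item \emph{The VC-dimension is unbounded.} Proposition \ref{prop:critlower} with $m=2^t$ gives $L^r_{\calH}\geq2^{\e^{-\Omega(1)}}$, and Corollary \ref{cor:upper} gives the matching upper bound.
\end{enumerate}

Suppose (c) holds with $r=k-1$, and let $F$ be any array on $[n]^k$. Take a matrix $f_{I,\theta}\in\calM$ with shattered columns $\kappa^1,\dots,\kappa^n$. By symmetry, assume $I=[k-1]$. Every $J\not\subseteq I$ contains $k$, so we may set $\lambda_J(a_J)=\kappa^{a_k}_J$. Use $\theta$ for $J\subsetneq I$, and let $\lambda_I(a_I)$ be a row whose entries on these columns are $F(a_I,1),\dots,F(a_I,n)$. This blowup is $F$. So $\calH$ has rank $k$, a contradiction.

Finally we give examples. Consider the $k$-partite $k$-graphs in which $(x_1,\dots,x_k)\in U_{[k]}$ is an edge exactly when, respectively,
$$
S(x_{[r]})=1,\qquad S(x_{[r]})<t(x_{r+1}),\qquad t(x_{r+1})=t(x_{r+2})\in S(x_{[r]}).
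$$
Here $r\leq k$, $r\leq k-1$ and $r\leq k-2$ respectively. The parts and the functions are arbitrary, with $t$ real-valued and $S$ taking Boolean, real and set values respectively. Each class is hereditary and has rank at least $r$.

In each class, only $2^{O(n^r\log n)}$ arrays on $[n]^{r+1}$ arise by fixing $k-r-1$ vertices. In the third class this is because one of $x_1,\dots,x_{r+2}$ must be among the fixed vertices, so only $O(n^r)$ membership bits matter. Hence each class has rank exactly $r$.

Now let $r<k$. In the first class, $H$ is determined by a coloring of $r$-tuples with $O(1)$ colors. In the second, it is determined with error $\e/8$ by such a coloring with $\e^{-O(1)}$ colors, obtained by rounding $S$ and $t$ to quantiles of $t$. Proposition \ref{prop:ral} and Lemma \ref{lem:convert} turn these into upper bounds on $L^r_{\calH}$. The defining formulas of the second and third classes give allowed templates with, respectively, unboundedly many distinct rows and unbounded VC-dimension. So the three classes fall under (a), (b) and (c). \qed

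\section{The pairs partition of a $3$-graph}\label{sec:three}

We recall the definitions from \cite{T3,T4}. A \emph{$(t,\ell)$-decomposition} is a decomposition with $\ell_1(\calP)=t$ and $\ell_2(\calP)\leq\ell$. Put $\vartheta=\e_2(\ell)$. A cell $C\subseteq X\times Y$, where $X,Y\in\calP_1$, \emph{has $\dev_2(\vartheta)$} if
$$
\E\prod_{i,j\in\{0,1\}}(\one_C(x_i,y_j)-d_C)\leq\vartheta,
$$
averaging over $X^2\times Y^2$. A polyad $K\subseteq X\times Y\times Z$ \emph{has $\dev_{2,3}(\e_1,\vartheta)$} if its three cells have $\dev_2(\vartheta)$, and $g=(H-d_H(K))\one_K$ satisfies
$$
\E\prod_{i,j,l\in\{0,1\}}g(x_i,y_j,z_l)\leq\e_1(d_1d_2d_3)^4,
$$
averaging over $X^2\times Y^2\times Z^2$. Here $d_1,d_2,d_3$ are the densities of the three cells. (In \cite{T4} they may differ from the densities by $\vartheta$. This affects only absolute constants below.)

The decomposition is \emph{$\dev_{2,3}(\e_1,\e_2(\ell))$-regular} if such cells and such polyads cover all but an $\e_1$ fraction of $V^2$ and $V^3$, respectively. Consider the pairs $(T,L)$ such that every sufficiently large $H\in\calH$ has a regular $(t,\ell)$-decomposition with $t\leq T$ and $\ell\leq L$. The least $T$ and the least $L$ occurring in such pairs are $T_{\calH}(\e_1,\e_2)$ and $L_{\calH}(\e_1,\e_2)$.

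The main difference from Definition \ref{def:reg} is that the lower error depends on $\ell$ but not on $t$. The next lemma replaces Lemma \ref{lem:coherent}. Its proof is a standard Cauchy--Schwarz argument and appears in the appendix.

\begin{lemma}\label{lem:dev}
There is an absolute constant $C_0$ such that the following holds for $\e_1,\e_2$ as in Theorem \ref{thm:three} and $\alpha=C_0\e_1^{1/8}$. Every $\dev_{2,3}(\e_1,\e_2(\ell))$-regular $(t,\ell)$-decomposition is $\alpha$-coherent, and it is $(m,\alpha)$-smooth whenever $2^{16m}\leq1/\e_2(\ell)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:three}]
The proof of Gowers' regularity lemma bounds both quantities by $f^{(m)}(1)$, where $m$ is polynomial in $1/\e_1$ and $f(x)=\Tw(p(1/\e_2(x),1/\e_1))$ for a fixed polynomial $p$. See the introduction and appendix of \cite{T3}. For small $\e_1$ we have $f\leq\Phi\circ\Phi$, which gives the upper bound.

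For the lower bound, $\calH$ has rank $3$. We use the setup of Section \ref{sec:lower} with $k=r=3$ and with $\alpha$ from Lemma \ref{lem:dev}. Fix any bound $T$ on $t$ and $\ell$. For $n\geq1/\alpha$, put $m=\lfloor\frac1{16}\log(1/\e_2(n))\rfloor\geq n_0$. The \emph{round at $n$} consists of the following twelve functions:
\begin{enumerate}[(i)]
\item the function $g_{2,n}$ from Lemma \ref{lem:force};
\item $\Enc_n(\langle w_m(x_1),w_m(x_2)\rangle,w_n(x_3))$ and $\Enc_n(\langle w_m(x_2),w_m(x_3)\rangle,w_n(x_1))$;
\item the nine members of $\calG'([3],m,3)$.
\end{enumerate}
Suppose these are available for a regular $(t,\ell)$-decomposition, and $[3]$ has depth $n$. By (i), $\ell\geq n$. Hence $\e_2(\ell)\leq\e_2(n)$, and the decomposition is $(m,\alpha)$-smooth. By (ii) and Lemma \ref{lem:decode}, both inner products are known. By Lemma \ref{lem:ip}, $[3]$ has depth $m$. By (iii), it has depth
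$$
\Tw^{(3)}(m)\geq\Tw(2^{2^m})\geq\Tw(2^{16(m+1)})\geq\Phi(n).
$$

Begin the master list with $\calG'([3],n_0,q)$, which gives depth $n_1=\Ack_3(q)\geq1/\alpha$. Then add the rounds at $n_1,\Phi(n_1),\dots,\Phi^{(q)}(n_1)$. This uses at most $3q+12(q+1)\leq s$ functions. The last round gives $\ell\geq n$ for $n=\Phi^{(q)}(n_1)\geq\Phi^{(q)}(1)$. Depth $n$ also gives $bt\geq2^n$, so $t\geq n$. Since $q=\Omega(\e_1^{-1/24})$, and $V$ may be arbitrarily large for each $T$, the theorem follows.
\end{proof}

\appendix
\section{}

\begin{proof}[Proof of Lemma \ref{lem:dev}]
Let $\vartheta=\e_2(\ell)\leq(\e_1/\ell)^{40}$. For a function $u$ on $X\times Y$, write $Q(u)=\E\prod_{i,j}u(x_i,y_j)$. This is the sum of the fourth powers of the normalized singular values of $u$. So for a product set $S$ of density $\mu$,
\begin{equation}\label{eq:box}
|\E u\one_S|\leq\mu^{1/2}Q(u)^{1/4}.
\end{equation}
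In particular, if $C$ has $\dev_2(\vartheta)$, then $\one_C-d_C$ has cut norm at most $\vartheta^{1/4}$ on $X\times Y$.

In the sum defining smoothness, the cells without $\dev_2(\vartheta)$ contribute at most $2\e_1$. If $2^{16m}\leq1/\vartheta$, the others contribute at most $\ell4^m\alpha^{-2}\vartheta^{1/4}\leq\ell\alpha^{-2}\vartheta^{1/8}\leq\e_1$. This proves smoothness.

Call a cell \emph{good} if it has $\dev_2(\vartheta)$ and density at least $\e_1/\ell$. Call a polyad \emph{good} if it has $\dev_{2,3}(\e_1,\vartheta)$ and its cells are good. The other cells and polyads have total measure $O(\e_1)$, and we set $\nu=0$ on them. For the good ones, run the proof of Lemma \ref{lem:coherent} inside each product of vertex classes, with $\vartheta^{1/4}$ in place of $\xi$. The applications of Lemma \ref{lem:count} cost $O(\ell^3\vartheta^{1/4})=O(\e_1)$ in total.

It remains to replace the use of (R2). Let $K\subseteq X\times Y\times Z$ be good, let $d_1$ be the density of its cell in $X\times Y$, and let $d=d_1d_2d_3$. All averages below are over $X,Y,Z$. By Lemma \ref{lem:count}, $K$ has density at least $d/2$. So by symmetry it suffices to show, for every $Z'\subseteq Z$, that
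$$
\Gamma:=\E_{x,y}\big|\E_z\one_{Z'}(z)g(x,y,z)\big|=O(\e_1^{1/8}d).
$$
Put $u_{z,z'}(x,y)=g(x,y,z)g(x,y,z')$. By Cauchy--Schwarz, $\Gamma^2\leq d_1\E_{z,z'}|\E u_{z,z'}|$. The function $u_{z,z'}$ is supported on the product of the common neighborhoods of $z,z'$ in the other two cells. Let $\mu(z,z')$ be the density of this product. By Lemma \ref{lem:count},
$$
\E\mu\leq d_2^2d_3^2+4\vartheta^{1/4}\leq2d_2^2d_3^2.
$$
By hypothesis, $\E Q(u_{z,z'})\leq\e_1d^4$. Now \eqref{eq:box} and H\"older's inequality give
$$
\Gamma^2\leq d_1(\E\mu)^{1/2}\big(\E Q(u_{z,z'})\big)^{1/4}\leq\sqrt2\,\e_1^{1/4}d^2,
$$
as required.
\end{proof}

\end{document}
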